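\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\widehat{\mathbb A}_N}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\w}{\mathsf w}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\gb}{\bar\gamma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ex}{Ex}
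\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{A Microscopic Derivation of the Stochastic Hartree-Fock Equation Beyond the Ehrenfest Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an isolated Fermi gas in three dimensions, in the joint mean-field and semiclassical scaling $\hbar=N^{-1/3}$. We prove that, up to times $N^c$, its reduced density matrices are given in trace norm by an average over Hartree-Fock trajectories with Gaussian random initial data. Nothing is assumed about the stability of the Hartree-Fock flow, which may be chaotic. Earlier derivations without such an assumption reach at most times of order $\log N$. The potentials are smooth, and the initial state is quasi-free with a power-law tail in phase space.
\end{abstract}

\section{Introduction}

The time-dependent Hartree-Fock equation was derived from many-body quantum dynamics by Bardos, Golse, Gottlieb and Mauser \cite{BGGM} for bounded interactions, and by Fr\"ohlich and Knowles \cite{FK} for the Coulomb interaction. Two limitations are pointed out in \cite{FK}. The scaling used there does not describe a confined gas or the bulk of a large atom, and the rate of convergence deteriorates as time grows.

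The scaling appropriate to $N$ fermions in a volume of order one is
\begin{equation}\label{H}
\ii\hbar\,\partial_t\Psi=H_N\Psi,\qquad H_N=\sum_i h_i+\frac1N\sum_{i<j}w(x_i-x_j),\qquad \hbar=N^{-1/3},
\end{equation}
where $h=p^2/2+v(x)$ and $p=-\ii\hbar\nabla$. It was introduced in \cite{NS,Sp}. For regular $w$ the Hartree-Fock approximation in this scaling was established in \cite{EESY,BPS,PP}, and for mixed states in \cite{BJPSS}; see \cite{PRSS,CLS} for singular $w$.

The limitation on time has remained. For general data, all error bounds known to us grow at least exponentially in $t$. They carry no information after a time of order $\log N$, the Ehrenfest time of the problem. Longer times have been reached in special situations, such as near a stable equilibrium; see \cite{CR} for classical particles. There is a real obstruction. The density fluctuates by a negative power of $N$, and an unstable flow makes this fluctuation macroscopic in logarithmic time (see \cite{HN} for the classical case). After that, one does not expect any single Hartree-Fock trajectory to describe the gas.

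Ayik's \emph{stochastic mean-field theory} \cite{Ay,LA} proposes a remedy. It is the fermionic form of the truncated Wigner approximation \cite{Po}. One adds to the initial density matrix a Gaussian fluctuation with the quantum-mechanical covariance, solves the mean-field equation, and averages. The prescription ignores interference between different trajectories, and in a closed chaotic system this interference also sets in at the Ehrenfest time. Its validity at later times is therefore not obvious, even heuristically.

Our main result, Theorem \ref{main}, is that the prescription is correct for polynomially long times. If $\gamma_N^{(k)}(t)$ is the normalized $k$-particle density matrix of the gas and $\omega(t)$ is the random Hartree-Fock trajectory, then
\[
\gamma_N^{(k)}(t)\;\approx\;N^{-k}\,\E\bigl[\omega(t)^{\otimes k}\bigr]\,\Sigma^{(k)}_-\qquad\text{for }0\le t\le N^c,
\]
where $\Sigma_-^{(k)}$ antisymmetrizes. The interaction may have either sign and need not be small. We assume no stability, decay or regularity of $\omega(t)$.

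The price is a hypothesis on the initial state: its phase-space density must have a power-law tail, which we call the \emph{halo}. The tail may be arbitrarily steep, and its relative mass may tend to zero with $N$. Halo particles keep crossing the bulk at high speed, and they destroy the interference between trajectories. That scattering causes decoherence is an idea of Joos and Zeh \cite{JZ}, and that decoherence restores classical behaviour goes back to \cite{GH,ZP}. The closest rigorous results we know are those of Hern\'andez, Ranard and Riedel \cite{HRR} and of Galkowski and Zworski \cite{GZ}. They prove quantum-classical correspondence beyond the Ehrenfest time for a fixed number of degrees of freedom subject to Lindblad noise. Here the evolution is unitary, and the noise has to be derived from the Schr\"odinger equation.

We use two formal devices from physics. The first is the Hubbard-Stratonovich representation of the propagator as an integral over one-body potentials \cite{Le}. The second is the expansion in the difference between the forward and the backward potential \cite{FV,Po}. The proof has four steps.
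\begin{itemize}
\item[(a)] Show that the gas responds weakly to potentials that are rapidly oscillating or far away, and that the halo detects all other potentials.
\item[(b)] Deduce that a finite-dimensional version of the double integral over potentials is close to an integral against an explicit positive density $\mathfrak p$.
\item[(c)] Show that the finite-dimensional integral approximates the many-body state in norm.
\item[(d)] Identify $\mathfrak p$ with the law of the mean field in the stochastic theory.
\end{itemize}
We never compare two solutions of a nonlinear equation over a long time, and so no exponential growth appears.

Sections \ref{s:HF} and \ref{s:qf} introduce the stochastic Hartree-Fock equation and quasi-free states. The result is stated in Section \ref{s:main}. Step (a) is carried out in Section \ref{s:one}, and the other steps in Section \ref{s:proof}.

\subsubsection*{Conventions}
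The operator, trace and Hilbert-Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. Points of phase space are $z=(x,p)$. We set $\jb z=(1+|z|^2)^{1/2}$ and write $\Omega$ for the operator $(1+x^2+p^2)^{1/2}$. We fix a smooth cutoff $\vartheta$, equal to one on the unit ball and zero outside the ball of radius two. Constants $C$ and $c'$ are positive and independent of $N$, and $N$ is always large.

Weyl quantization is denoted by $\Op$. We use its composition formula \cite[Ch.~4]{Zw} and the facts \cite[Ch.~9]{DS}
\begin{equation}\label{weyl}
\tr\Op(b)=(2\pi)^{-3}N\int b,\qquad \|\Op(b)\|_2\le\sqrt N\|b\|_{L^2},\qquad \|\Op(b)\|_1\le CN\|b\|_{W^{7,1}}.
\end{equation}

\section{The stochastic Hartree-Fock equation}\label{s:HF}

Let $0\le\gamma\le1$ be an operator on $L^2(\R^3)$ with $\tr\gamma=N$, and set $\gb=1-\gamma$. Fix an orthonormal basis $(\varphi_i)$ and $\nu\in\mathbb N$. With independent standard complex Gaussians $G_{ij}$, define
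\[
G=\sum_{i,j\le\nu}G_{ij}|\varphi_i\rangle\langle\varphi_j|,\qquad
\xi=2^{-1/2}\bigl(\gamma^{1/2}G\gb^{1/2}+\gb^{1/2}G^*\gamma^{1/2}\bigr).
\]
The cutoff $\nu$ only serves to make $\xi$ trace class, and will be sent to infinity. For bounded $Y$ and bounded self-adjoint $A$,
\begin{equation}\label{cov}
\E|\tr\xi Y|^2\le\|Y\gamma^{1/2}\|_2^2+\|\gamma^{1/2}Y\|_2^2,\qquad \lim_{\nu\to\infty}\E(\tr\xi A)^2=\tr\gamma A\gb A.
\end{equation}
The limit is the variance of $\sum_iA_i$ in the quasi-free state with density matrix $\gamma$.

Write $\varrho[\omega](x)=\omega(x;x)$, and let $\Ex(\omega)$ be the exchange operator, with kernel $N^{-1}w(x-y)\omega(x;y)$. The \emph{stochastic Hartree-Fock equation} is
\begin{equation}\label{SHF}
\ii\hbar\,\partial_tu=\Bigl(h+\frac1Nw*\varrho\bigl[u(\gamma+\xi)u^*\bigr]-\Ex(u\gamma u^*)\Bigr)u,\qquad u(0)=1,\qquad \omega(t)=u(t)\gamma u(t)^*.
\end{equation}
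For $\xi=0$ this is the usual Hartree-Fock equation. The randomness lies in the initial data alone, and it acts through the direct term. If $\hat w\in L^1$, the nonlinearity is locally Lipschitz in operator norm, so there is a unique global unitary solution.

\section{Quasi-free states}\label{s:qf}

We let $H_N$ act on fermionic Fock space. As in \cite{FK}, the second quantization of a $k$-particle operator $a$ is normalized as
\[
\A(a)=N^{-k}\sum_{i_1,\dots,i_k\text{ distinct}}a_{i_1\dots i_k},
\]
and $\Sigma_-^{(k)}$ is $k!$ times the antisymmetric projector. We write $\Gamma(u)=\bigoplus_nu^{\otimes n}$.

The gauge invariant quasi-free state $\rho$ with density matrix $\gamma$ is characterized by
\[
\tr\rho\,\Gamma(W)=\det X,\qquad X=1+\gamma^{1/2}(W-1)\gamma^{1/2}.
\]
Take $W=u_-^*u_+$ with bounded $u_\pm$. Differentiating $k$ times in $W$ gives
\begin{equation}\label{wick}
\tr\bigl(\A(a)\Gamma(u_+)\rho\,\Gamma(u_-)^*\bigr)=\tr(B\,\mathcal D_k),
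\end{equation}
where
\begin{equation}\label{B}
B=N^{-k}(\gamma^{1/2}u_-^*)^{\otimes k}\,a\,(u_+\gamma^{1/2})^{\otimes k},\qquad \mathcal D_k=\det X\,(X^{-1})^{\otimes k}\Sigma_-^{(k)}.
\end{equation}
The operator $\mathcal D_k$ is entire in $W$. The decoherence between $u_+$ and $u_-$ is measured by
\[
\cV=\|\gb^{1/2}(W-1)\gamma^{1/2}\|_2.
\]

\begin{lemma}\label{l:det}
If $u_\pm$ are unitary, then $\cV$ is unchanged under $W\mapsto W^*$, and $\|\mathcal D_k\|\le C_k\ee^{-\cV^2/2}$. If $\|u_\pm^*u_\pm-1\|\le1/2$, then
$\|\mathcal D_k\|\le C_k\exp\bigl(\frac12\sum_\pm\tr\gamma(u_\pm^*u_\pm-1)\bigr)$.
\end{lemma}

\begin{proof}
Up to the factor $k!$, the norm of $\mathcal D_k$ is the product of all but the $k$ smallest singular values of $X$. For unitary $W$, expanding gives $\tr(X^*X-1)=-\cV^2$. The first claims follow, since $s\le\ee^{(s^2-1)/2}$. In general $X=Y_-^*Y_+$ with the column operators $Y_\pm=(\gb^{1/2},u_\pm\gamma^{1/2})^{\mathsf T}$. Hence $X=|Y_-|\,O\,|Y_+|$ with $\|O\|\le1$ and $|Y_\pm|^2=1+\gamma^{1/2}(u_\pm^*u_\pm-1)\gamma^{1/2}$. Now use that $\mathcal D_k/k!$ is multiplicative in $X$.
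\end{proof}

\section{The main result}\label{s:main}

Let $\mu,c>0$ and $T=N^c$. The potentials and the initial state may depend on $N$. We assume the following for all $l$ and $\alpha$.
\begin{itemize}
\item[(A1)] $v$ and $w$ are real, $w$ is even, and $\jb x^l(|\partial^\alpha v|+|\partial^\alpha w|)\le C_{l,\alpha}T^{1+l+|\alpha|}$.
\item[(A2)] $0\le\gamma\le1$, $\tr\gamma=N$, and $\|[x,\gamma]\|_1+\|[p,\gamma]\|_1\le CTN\hbar$.
\item[(A3)] $\gamma=\gamma_{\rm c}+\Op(f)$, where $\|\Omega^l\gamma_{\rm c}\Omega^l\|_1\le C_lT^lN$ and $f$ is real with
\[
|\partial^\alpha f(z)|\le C_\alpha\jb z^{-\mu-|\alpha|},\qquad f(z)\ge T^{-1}\jb z^{-\mu}\quad\text{for }|z|\ge T.
\]
\end{itemize}
Condition (A2) is the semiclassical structure of \cite{BPS}, and (A3) describes the halo. Define $\gamma_N^{(k)}(t)$ by
\[
\tr\bigl(a\,\gamma_N^{(k)}(t)\bigr)=\tr\bigl(\A(a)\,\ee^{-\ii tH_N/\hbar}\rho\,\ee^{\ii tH_N/\hbar}\bigr).
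\]

\begin{theorem}\label{main}
There is a $\mu_0$ such that for every $\mu\ge\mu_0$ there is a $c>0$ with the following property. Assume (A1)--(A3), let $k\in\mathbb N$, and let $\omega(t)$ be given by \eqref{SHF}. Then, for large enough $N$ and all $0\le t\le N^c$,
\[
\limsup_{\nu\to\infty}\Bigl\|\gamma_N^{(k)}(t)-N^{-k}\,\E\bigl[\omega(t)^{\otimes k}\bigr]\Sigma_-^{(k)}\Bigr\|_1\le N^{-c}.
\]
\end{theorem}

\begin{remark}
Both operators have trace $1+O(1/N)$. Since $k$ is arbitrary, the theorem identifies the full statistics of every bounded one-particle observable $\A(a)$ with that of the random variable $N^{-1}\tr a\omega(t)$.
\end{remark}

\begin{remark}
Condition (A1) covers all fixed Schwartz potentials, and also the truncated Coulomb and Newton potentials $\pm\vartheta(x/T)(x^2+T^{-2})^{-1/2}$. Conditions (A2) and (A3) hold for the coherent-state quantization $\gamma_1$ of any fixed, normalized, smooth profile with values in $[0,1]$ that is proportional to $\jb z^{-\mu}$ at infinity. They also hold for $(1-N^{-c/2})\gamma_0+N^{-c/2}\gamma_1$, whenever $\gamma_0$ satisfies (A2) and the moment bounds required of $\gamma_{\rm c}$. For instance, $\gamma_0$ may be the projector of a Slater determinant.
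\end{remark}

\begin{remark}
We do not treat the untruncated Coulomb potential, nor states without a halo, such as exact Slater determinants. The exponent $c$ is very small, and we do not reach the time scale of two-body collisions.
\end{remark}

\section{One-particle dynamics in a given potential}\label{s:one}

\subsection{Some notation}
Set $q=1000$ and $\tau=N^{-1/q}$. The other parameters are fixed in the order
\[
L,\quad\mu,\quad V,\quad R,\quad j,\quad\ell,\quad S,\quad T.
\]
Each of $L,V,R,S,T$ is $N$ raised to a sufficiently small positive exponent, and each of $\mu,j,\ell$ is sufficiently large, given the earlier choices. In particular $V^{4\mu}\le L$ and $(2/R)^j\le N^{-1}$. We put
\[
M=L^2/\tau,\qquad\delta=MN^{-1/2}.
\]
We write $a\lesssim b$ if $a\le CT^Cb$ with an exponent that does not depend on $c$. Such factors are smaller than any given power of $S$. The symbol $\Lambda$ stands for $L^C$ with an absolute constant $C$, and $L$ is so small that $\Lambda\le\tau^{-1/10}$ at each occurrence. All estimates are uniform in the final time $t\in(0,T]$.

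Let $\cK$ be the real space $H^\ell(\R^3)$ with scalar product $\int\psi(1-\Delta)^\ell\psi'$. Potentials are elements of $\cY=L^2([0,t];\cK)$. Its norm is $|\cdot|$, and its scalar product $\ip\cdot\cdot$ is extended bilinearly to complex potentials. Let $u_\phi(s)$ be the propagator of $h+\phi(s)$, and set
\[
\alpha_s(a)=u_\phi(s)^{-1}a\,u_\phi(s),\qquad A_\phi(\eta)=\int_0^t\alpha_s(\eta(s))\,\dd s.
\]
The \emph{density} $m(\phi)\in\cY$ and the \emph{covariance} $\cC_\phi$ are defined by
\[
\ip\eta{m(\phi)}=N^{-1}\tr\gamma A_\phi(\eta),\qquad \ip\eta{\cC_\phi\eta}=N^{-1}\tr\gamma A_\phi(\eta)\gb A_\phi(\eta).
\]
The operator $\w=w*(1-\Delta)^\ell$ is symmetric on $\cK$, and $\|\w\|\lesssim1$. The mean field generated by the density is $\w m(\phi)=N^{-1}w*\varrho[u_\phi\gamma u_\phi^{-1}]$. The derivative of $m$ is the \emph{response} $\chi_\phi$:
\begin{equation}\label{chi}
\ip\psi{\chi_\phi\eta}=\frac\ii{N\hbar}\iint_{s'<s}\tr\gamma\bigl[\alpha_{s'}(\eta(s')),\alpha_s(\psi(s))\bigr]\,\dd s'\dd s.
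\end{equation}
Exchanging $\psi$ and $\eta$ and subtracting, we find for real $\phi$
\begin{equation}\label{adj}
|\chi_\phi\psi|\lesssim|\chi_\phi^*\psi|+(N\hbar)^{-1}\|[\gamma,A_\phi(\psi)]\|_1=:\mathcal N_\phi(\psi).
\end{equation}

The \emph{strip} is the set $|\im\phi|\le\hbar/T$. There $u_\phi$ is holomorphic and within $CT^{-1/2}$ of a unitary. By Cauchy's estimate, each derivative in $\phi$ costs a factor $\lesssim\hbar^{-1}$. In particular $\|\chi_\phi\|\lesssim\hbar^{-1}$, and this is all we shall know about the full response. In the strip we also have
\begin{equation}\label{mom}
\|\Omega^lu_\phi(s)^{\pm1}\Omega^{-l}\|\lesssim(1+|\phi|)^l\qquad(l\le\ell/2).
\end{equation}
This follows by commuting $x^\alpha p^\beta$ with $h+\phi$ and using induction on $2|\alpha|+|\beta|$. By (A3) and \eqref{weyl}, $\|\Omega^l\gamma\Omega^l\|_1\lesssim N$ for $l\le\mu/3$.

\subsection{Averaging}

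\begin{lemma}\label{l:av}
Consider disjoint intervals $I\subset[0,t]$ of length at most $\theta\le1$, an integer $2\le r\le\ell/4$, and $K\ge1$. Let $\phi\in\cY$ satisfy $|\phi|\lesssim1$ and $|\phi-\phi^\sharp|\le\epsilon$, where $\|\partial_s^i\phi^\sharp(s)\|_\cK\le K$ on each $I$ for $i\le r$. Let $\gamma'$ be self-adjoint with $\|\Omega^r\gamma'\Omega^r\|_1\le KN$, and define $\chi'$ by \eqref{chi} with $\gamma'$ in place of $\gamma$. Suppose that $\psi$ is supported in the intervals and is orthogonal on each of them to polynomials in $s$ of degree less than $r$. Then
\[
\|A_\phi(\psi)\gamma'\|_1\lesssim NK^{r+1}(\theta^r+\theta^2\epsilon)|\psi|,\qquad
|\chi'^*\psi|\lesssim K^{r+1}\bigl(\theta^2+\hbar^{-1}(\theta^r+\theta^2\epsilon)\bigr)|\psi|.
\]
The second bound holds for $|1_I\chi'^*1_I\psi|$ without the orthogonality.
\end{lemma}

\begin{proof}
Define linear maps $\mathsf a_i(s)$ from $\cK$ to differential operators by $\mathsf a_0\psi=\psi$ and
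\[
\mathsf a_{i+1}\psi=(\partial_s\mathsf a_i)\psi+\tfrac\ii\hbar[h+\phi^\sharp,\mathsf a_i\psi].
\]
Then $\mathsf a_i\psi$ has order at most $i$ in $p$, with coefficients $\lesssim K^i\|\psi\|_\cK$. On $I=(s_-,s_+)$ put $\psi_0=\psi$ and $\psi_{i+1}(s)=\int_s^{s_+}\psi_i$, so that $|\psi_i|\le\theta^i|\psi|$. Integrate the derivative of $\alpha_s(\mathsf a_i\psi_{i+1})$ and sum over $i<r$. This gives
\[
\int_{s'}^{s_+}\!\alpha_s(\psi)=\sum_{i<r}\alpha_{s'}(\mathsf a_i\psi_{i+1})+\int_{s'}^{s_+}\!\alpha_s\Bigl(\mathsf a_r\psi_r+\sum_{1\le i<r}\tfrac\ii\hbar[\phi-\phi^\sharp,\mathsf a_i\psi_{i+1}]\Bigr).
\]
The orthogonality says that $\psi_1,\dots,\psi_r$ vanish at $s_-$. Summing over the intervals, $\int_{s'}^t\alpha_s(\psi)$ equals the boundary terms at $s'$ plus an operator $E(s')$. By \eqref{mom}, $\|E(s')\Omega^{-r}\|\lesssim K^r(\theta^r+\theta^2\epsilon)|\psi|$. Taking $s'=0$ gives the first bound.

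Now insert this decomposition into \eqref{chi}. The commutator of $\eta(s')$ with $\mathsf a_i\psi_{i+1}(s')$ vanishes for $i=0$. For $i\ge1$ it carries a factor $\hbar$, and $|\psi_{i+1}|\le\theta^2|\psi|$. This proves the second bound. On a single interval the orthogonality was not used.
\end{proof}

\subsection{Discretization and pseudo-orbits}

The intervals $[i\tau,(i+1)\tau)\cap[0,t]$ are called \emph{cells}. Let $P_{\rm t}$ be the orthogonal projector onto functions that are polynomials in $s$ of degree at most $q$ on each cell. Let $(e_a)$ be the orthonormal basis of $\cK$ obtained by applying $(1-\Delta)^{-\ell/2}$ to the Hermite functions, ordered by degree. Let $P_{\rm x}$ project onto $\cK_L=\operatorname{span}\{e_a:a\le L\}$. We set
\[
P=P_{\rm t}P_{\rm x},\qquad Q=1-P,\qquad \cX=P\cY,\qquad D=\dim\cX.
\]
Then $D\lesssim L/\tau$, so that $N^{CD}=\ee^{o(M)}$.

The $L$-th eigenvalue of the harmonic oscillator is of order $L^{1/3}$. Hence, for $y\in(1-P_{\rm x})\cK$ and $l\le\ell/2$, we have $|y(x)|+|(\w y)(x)|\lesssim L^{-l/6}\jb x^l\|y\|_\cK$. In particular
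\begin{equation}\label{tail}
|y(x)|+|(\w y)(x)|\le N^{-10}\jb x^{\mu/20}\|y\|_\cK.
\end{equation}
Fix an invertible symmetric operator $\w'$ on $\cK_L$ with $\|\w'-P_{\rm x}\w P_{\rm x}\|\le N^{-10}$. We call $\phi\in\cX$ a \emph{pseudo-orbit} if
\[
|\phi-\w'Pm(\phi)|\le L\delta.
\]
Since $\|m(\phi)(s)\|_\cK\le C$, pseudo-orbits satisfy $|\phi|\lesssim1$. Let $\cU\subset\cY$ be the set of real potentials within distance $N^{-2/5}$ of a pseudo-orbit.

\begin{lemma}\label{l:fine}
(i) Every pseudo-orbit satisfies $|Qm(\phi)|+|Q\w m(\phi)|\le\delta$, and hence $|\phi-\w m(\phi)|\le2L\delta$.

(ii) Let $\phi\in\cU$ and $y\in\cY$. Then $\mathcal N_\phi(Qy)+\mathcal N_\phi(\w Qy)\lesssim\tau^2|y|$. Moreover $\|1_I\chi_\phi1_I\|\lesssim\tau^2$ for every cell $I$.
\end{lemma}

\begin{proof}
Let $\phi$ be a pseudo-orbit. A \emph{word} of length $l$ is an operator $a$ obtained from $\psi_0\in\cK$ by $l$ operations, each of the form $\frac\ii\hbar[h,\cdot]$ or $\frac\ii\hbar[\psi_i,\cdot]$ with a new variable $\psi_i\in\cK$. Its \emph{moment} $F_a(s)=N^{-1}\tr\gamma\alpha_s(a)$ is a multilinear form on $\cK$. For $l\le q$ its norm is $\lesssim1$, by \eqref{mom}. The word of length zero gives $m(\phi)$. With the two extensions $a'$ and $a''$ of $a$, we have
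\begin{equation}\label{hier}
\partial_sF_a=F_{a'}+F_{a''}(\dots,\phi(s)).
\end{equation}

Call a function of $s$ \emph{$i$-regular} if it is a sum of two terms, one with derivatives of order at most $i$ that are $\lesssim1$ on each cell, and one with $L^2$ norm $\lesssim L\delta$. The moments are $0$-regular. Suppose that those of length at most $q-i$ are $i$-regular. Then so is $\phi$, because $P$ is bounded on $L^2$ and on $C^i$ of a cell, uniformly in the length of the cell. Since moments are bounded, the right side of \eqref{hier} is $i$-regular for words of length less than $q-i$. These moments are therefore $(i+1)$-regular. By induction, $\phi$ is $q$-regular.

Write $Q=(1-P_{\rm t})+(1-P_{\rm x})P_{\rm t}$. For the first part apply Lemma \ref{l:av} to the cells, with $r=q$, $\gamma'=\gamma$ and $K\lesssim1$. Take $\epsilon\lesssim L\delta$ for (i) and $\epsilon=2N^{-2/5}$ for (ii), and recall that $\tau^q=N^{-1}$. The second part contributes $O(N^{-9})$, by \eqref{tail} and \eqref{mom}.
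\end{proof}

\subsection{The motion of the halo}

Let $\phi$ be real and within $N^{-1/3}$ of a pseudo-orbit. Put $U=v+\phi$. We denote by $b_s$ the transport of a symbol $b$ along the classical flow of $p^2/2+U$.

\begin{lemma}\label{l:halo}
Along a trajectory $x(s)$ that starts at a point with $|z|\ge S$,
\begin{equation}\label{defl}
\int_0^t\sup_{|x-x(s)|\le1}\bigl(|\nabla U|+|\nabla^2U|\bigr)(s,x)\,\dd s\lesssim|z|^{-1}+N^{-1/3}.
\end{equation}
Along such trajectories the derivatives of the flow between any two times, up to order $\ell/2$, are $\lesssim1$. If $b$ is supported in $|z|\ge S$, then
\begin{equation}\label{egorov}
\|u_\phi(s)\Op(b)u_\phi(s)^*-\Op(b_s)\|_1\lesssim N\hbar^2\|b\|_{W^{20,1}}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l:fine}(i), (A1) and \eqref{mom}, we have $|\nabla U|+|\nabla^2U|\lesssim\jb x^{-2}+\epsilon(s)$ with $\int\epsilon\le N^{-1/3}$. In particular the momentum changes by $\lesssim1$. If $|p|\ge|z|/4T$, the coordinate along $p$ grows at speed at least $|p|/2$, so that $\int\jb{x(s)}^{-2}\dd s\le C/|p|$. Otherwise $|x(s)|\ge|z|/2$ for all $s\le T$. This proves \eqref{defl}.

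It follows that $T\int|\nabla^2U|\le1/2$ along the trajectory, and so the linearized flow is $O(T)$. Higher derivatives solve the linearized equation with sources of lower order. Finally, $\frac\ii\hbar[U,\Op(b)]$ has the symbol
\[
\frac\ii\hbar\int\hat U(\mathbf k)\,\ee^{\ii\mathbf k\cdot x}\bigl(b(x,p-\hbar\mathbf k/2)-b(x,p+\hbar\mathbf k/2)\bigr)\frac{\dd\mathbf k}{(2\pi)^3}.
\]
A Taylor expansion, \eqref{weyl} and Duhamel's formula give \eqref{egorov}.
\end{proof}

\subsection{Weak response and detection}

We define a subspace $\cL\subset\cY$ of slowly varying, localized densities. If $t\le2/S$, set $\cL=\{0\}$ and call $[0,t]$ the \emph{initial layer}. Otherwise the initial layer is $[0,1/S]$, and we divide $[1/S,t]$ into \emph{blocks} of length between $1/R$ and $2/R$. Let $\mathcal E\subset L^2(\R^3)$ be the spectral subspace on which $x^2/R^2-\Delta/T^4\le1$. Then $\cL$ consists of the functions that vanish on the initial layer and are, on each block, polynomials of degree less than $j$ with values in $(1-\Delta)^{-\ell}\mathcal E$. Let $\Pi$ be the orthogonal projector onto $\cL$.

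By Jensen's inequality, $\|\varrho\|_{L^2}\lesssim\|\varrho\|_{H^{-\ell}}$ on $\mathcal E$. Hence, for a unit vector $\zeta\in\cL$, the function $\varrho=(1-\Delta)^\ell\zeta$ satisfies
\begin{equation}\label{low}
\ip\zeta\eta=\iint\varrho\,\eta\,\dd x\,\dd s,\qquad \|\jb x^l\varrho(s)\|_{H^l}\le C_lR^{2l+1}.
\end{equation}

\begin{lemma}[Weak response]\label{l:weak}
Let $y\perp\cL$, $|y|\le1$ and $\psi=\w y$.

(i) If $\phi\in\cU$, then $\mathcal N_\phi(\psi)\lesssim S^{-1/2}$.

(ii) If $\phi_\pm$ are pseudo-orbits, then $|\ip\psi{m(\phi_+)-m(\phi_-)}|\lesssim S^{-1/2}|\phi_+-\phi_-|+L\delta$.
\end{lemma}

\begin{proof}
\emph{The initial layer.} Let $\phi$ be real with $|\phi|\lesssim1$, and put $\gamma_s=u_\phi\gamma u_\phi^*$. By Fourier transformation, $\|[\psi,\gamma_s]\|_1\le C\|\psi\|_{H^3}\|[x,\gamma_s]\|_1$. As in \cite{BPS}, the growth rate of $\|[x,\gamma_s]\|_1$ is at most $C\|[p,\gamma_s]\|_1$, and that of $\|[p,\gamma_s]\|_1$ is at most $C\|[\nabla U,\gamma_s]\|_1$. By (A2) and Gronwall's inequality, both are $\lesssim N\hbar$ for $s\le2/S$. So if $y$ is supported in the initial layer,
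\[
\int_0^t\|[\gamma,\alpha_s(\psi(s))]\|_1\,\dd s\lesssim N\hbar\,S^{-1/2}.
\]
This gives (i). It gives (ii) after integrating along the segment from $\phi_-$ to $\phi_+$. From now on $y$ vanishes on the initial layer. Split $\gamma=\gamma^{\rm in}+\Op(g)$ with $g=(1-\vartheta(z/S))f$.

\emph{The outer part.} We have $\|\jb zg\|_{W^{l,1}}\le C_l/S$. Lemma \ref{l:halo} yields
\[
\|[\Op(g),\alpha_s(\psi(s))]\|_1\lesssim N\hbar\,S^{-1}\|\psi(s)\|_\cK,
\]
which settles its contribution to (i). Up to an error $\lesssim\hbar^2$, its contribution to $m(\phi)$ is the classical density $m^{\rm cl}(\phi)$, defined by $\ip\eta{m^{\rm cl}}=(2\pi)^{-3}\iint\eta\,g_s$. For two potentials $\phi$ and $\phi'$, the difference of the transported symbols solves a transport equation with source $\nabla(\phi-\phi')\cdot\nabla_pg_s$. An $L^1$ estimate gives
\begin{equation}\label{lip}
|m^{\rm cl}(\phi)-m^{\rm cl}(\phi')|\lesssim S^{-1}|\phi-\phi'|.
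\end{equation}
This settles the contribution to (ii).

\emph{Smoothness of pseudo-orbits.} Let $K$ denote powers of $S$ whose exponents depend only on $j$ and $\ell$. They are smaller than $R^{1/2}$, and $\|\Omega^{10j}\gamma^{\rm in}\Omega^{10j}\|_1\le KN$. We claim that every pseudo-orbit satisfies
\begin{equation}\label{conormal}
|\phi-\phi^\sharp|\le KL\delta,\qquad \|(s\partial_s)^i\phi^\sharp(s)\|_\cK\le K\quad(i\le j)
\end{equation}
for some $\phi^\sharp$. We repeat the induction in the proof of Lemma \ref{l:fine}. We now use the moments of $\gamma^{\rm in}$, the derivative $s\partial_s$ on all of $(0,t]$, and the relation $\phi=\w m(\phi)+O(L\delta)$. In view of \eqref{lip}, there is only one new point to check: if $\phi^\sharp$ has $i$ such derivatives, then $m^{\rm cl}(\phi^\sharp)$ has $i+1$.

Let $U=v+\phi^\sharp$, $\mathcal T=\partial_s+p\cdot\nabla_x-\nabla U\cdot\nabla_p$ and $Z=s\partial_s-p\cdot\nabla_p$. Then
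\[
[\mathcal T,Z]=\mathcal T+(2\nabla U+s\partial_s\nabla U)\cdot\nabla_p.
\]
Thus $Z^lg_s$ solves the transport equation with sources linear in $\nabla_pZ^{l'}g_s$, $l'<l$. Its initial value $(-p\cdot\nabla_p)^lg$ obeys the same bounds as $g$, by (A3). Lemma \ref{l:halo} and induction on $l$ give $\|\jb zZ^lg_s\|_{W^{i-l,1}}\le K$ for $l\le i$. For $\eta\in\cK$ we have $\partial_s\int\eta g_s=\int p\cdot\nabla\eta\,g_s$. Apply $s\partial_s=Z+p\cdot\nabla_p$ to the right side $i$ times, integrating by parts in $p$. This proves the claim.

\emph{The inner part.} Write $y=y_1+y_2$, where $y_1$ is orthogonal on each block to polynomials of degree less than $j$, and $y_2(s)$ is $L^2$-orthogonal to $\mathcal E$. For $\w y_1$ use \eqref{conormal} and Lemma \ref{l:av} with $\theta=2/R$, $r=j$ and $\gamma'=\gamma^{\rm in}$. The contribution to (i) is at most $1/R$. The contribution to each of $\ip\psi{m(\phi_\pm)}$ is at most $L\delta$.

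For $y_2$, note that $(\w y_2)(x)=\int\tilde w(x-\cdot)y_2$ with $\tilde w=(1-\Delta)^\ell w$. Let $|x|\le\sqrt R$. By (A1), the $l$-th power of the oscillator defining $\mathcal E$ maps $\tilde w(x-\cdot)$ to a function of $L^2$ norm at most $C_lT^{2\ell+3-2l}$. Taking $l$ large, we obtain for all $x$
\[
|(\w y_2)(s,x)|\lesssim\bigl(N^{-5}+R^{-5j}\jb x^{10j}\bigr)\|y_2(s)\|_\cK.
\]
By \eqref{mom}, this contributes $O(N^{-4})$.
\end{proof}

The next lemma is the only place where the lower bound in (A3) is used. As in high-velocity inverse scattering \cite{EW}, fast particles measure the X-ray transform of the potential.

\begin{lemma}[Detection]\label{l:detect}
Let $\phi,\phi_\pm\in\cU$ and $\eta\in\cY$, and form $\cV$ with $u_\pm=u_{\phi_\pm}(t)$. Then
\begin{align}
|\Pi\eta|&\le L\ip\eta{\cC_\phi\eta}^{1/2}+R^{-1}|\eta|,\label{det1}\\
|\Pi(\phi_+-\phi_-)|&\le LN^{-1/2}(\cV+1)+R^{-1}|\phi_+-\phi_-|.\label{det2}
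\end{align}
\end{lemma}

\begin{proof}
Fix a unit vector $\zeta\in\cL$. Let $\varrho$ be as in \eqref{low}, extended by zero to $s\in\R$, and put $V_0=V^{1/100}$. Choose a smooth radial function $\varkappa\ge0$ supported in $1\le|p|\le2$, normalized so that
\[
\varkappa_1(\lambda):=2\pi\int_{p_1=\lambda}\varkappa=4\pi^2\int_{|\lambda|}^\infty\varkappa(r)\,r\,\dd r
\]
equals one for $|\lambda|\le1$. Define the vector-valued functions
\[
\beta(s,\cdot)=-\vartheta(\cdot/V_0)\nabla|\nabla|^{-1}\varrho(s),\qquad b(x,p)=V^{-2}\varkappa(p/V)\int\beta(s,x+sp)\,\dd s.
\]
Let $b^0_s(x,p)=b(x-sp,p)$ and $\varrho^0=\int\dv_xb^0_s\,\dd p$. The space-time Fourier transform of $\varrho^0$ at $(\lambda,\mathbf k)$ is $\varkappa_1(\lambda/V|\mathbf k|)\,\ii\mathbf k\cdot\hat\beta/|\mathbf k|$. Without the factors $\vartheta$ and $\varkappa_1$ this would be $\hat\varrho$.

By Hardy's inequality in $\mathbf k$, the cutoff $\vartheta$ causes an $L^2$ error of at most $R^C/V_0$. The factor $\varkappa_1$ causes an error of at most
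\[
V^{-1/4}\bigl\||\lambda|^{1/4}|\mathbf k|^{-1/4}\hat\varrho\bigr\|_{L^2}\le R^CV^{-1/4},
\]
since piecewise polynomials belong to $H^{1/4}$. Hence $\|\varrho^0-\varrho\|_{L^2}\le R^{-2}$.

We have $|\partial^\alpha b|\le R^{C_\alpha}V_0V^{-3}$. By \eqref{defl}, the trajectories starting in the support of $b$ differ from free ones by $\lesssim1/V$. They remain in the set where $|p|\le3V$ and $\operatorname{dist}(x,\R p)\le3V_0$. For fixed $x$ this set has volume at most $CV^3V_0^2\jb x^{-2}$. Therefore, if $g$ is $\dv_xb$ or a component of $b$,
\begin{equation}\label{tube}
\int|g_s|\,\dd p\le V^{1/10}\jb x^{-2},\qquad\int|g_s-g^0_s|\,\dd p\le V^{-1/2}\jb x^{-2}.
\end{equation}

The support of $g$ lies in $V\le|z|\le V^2$, where $f(1-f)\ge V^{-2\mu}/(CT)$. Divide $g$ by $f(1-f)$ and correct the result repeatedly with the composition formula. Each step gains a factor $\lesssim\hbar V^{2\mu}$. We obtain a symbol $g'$ with the same support such that
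\[
\|\Op(g)-\gamma\gb\Op(g')\|_1\le N^{-10},\qquad\|\Op(g')\|_2\le V^{3\mu}\sqrt N.
\]
Here the terms containing $\gamma_{\rm c}$ were discarded, as they carry an arbitrary power of $T/V$ by (A3). Since $Y\gamma\gb=(\gb Y\gamma)\gb+(\gamma Y\gb)\gamma$, every bounded $Y$ satisfies
\begin{equation}\label{param}
\|Y\Op(g)\|_1\le V^{3\mu}\sqrt N\bigl(\|\gb Y\gamma\|_2+\|\gamma Y\gb\|_2\bigr)+N^{-10}\|Y\|.
\end{equation}
By \eqref{egorov} and \eqref{tube},
\[
(2\pi)^3N^{-1}\tr A_\phi(\eta)\Op(\dv_xb)=\ip\zeta\eta+O(R^{-2})|\eta|.
\]
Together with \eqref{param} for $Y=A_\phi(\eta)$, this proves \eqref{det1}.

For \eqref{det2}, put $\eta=\phi_+-\phi_-$ and consider the final momenta $\mathcal M_\pm=\int p\cdot b^\pm_t\,\dd z$. We may replace $p$ by the bounded function $p\,\vartheta(p/3V)$. Then \eqref{egorov} and \eqref{param} with $Y=W-1$ give $|\mathcal M_+-\mathcal M_-|\le LN^{-1/2}(\cV+1)$. On the other hand, Newton's equation gives
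\[
\mathcal M_+-\mathcal M_-=-\iint\nabla\eta\cdot b_s^+\,\dd z\,\dd s-\int b(z)\cdot\int_0^t\bigl(\nabla U_-(s,x_+(s))-\nabla U_-(s,x_-(s))\bigr)\,\dd s\,\dd z.
\]
The first term is $\ip\zeta\eta+O(R^{-2})|\eta|$, by \eqref{tube}. By \eqref{defl},
\[
\sup_s|x_+(s)-x_-(s)|\le2T\int_0^t|\nabla\eta(s,x_+(s))|\,\dd s.
\]
Using \eqref{defl} once more, the second term is $\lesssim V^{-1}\iint|b^+_s||\nabla\eta|$. This is at most $V^{-1/2}|\eta|$.
\end{proof}

\subsection{Consequences for the discretized problem}

Let $\cX_1=\cX\cap\cL^\perp$, with orthogonal projector $P_1$. By \eqref{low} and approximation by step functions, $\|Q\Pi\|\le C\sqrt{R\tau}+R^CL^{-1/6}\le1/2$. Since $\cX\ominus\cX_1=P\cL$, it follows that $|\eta-P_1\eta|\le2|\Pi\eta|$ for $\eta\in\cX$. By \eqref{det1}, for $\phi\in\cU$ and $\eta\in\cX$,
\begin{equation}\label{caseA}
|P_1\eta|\le|\eta|/2\quad\Longrightarrow\quad\ip\eta{\cC_\phi\eta}^{1/2}\ge|\eta|/5L.
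\end{equation}
If $y\in\cX_1$, then $\w'y=\w y-Q\w y+O(N^{-10}|y|)$. Lemmas \ref{l:fine} and \ref{l:weak} give
\begin{equation}\label{caseB}
|\chi_\phi\w'y|+\mathcal N_\phi(\w'y)\lesssim S^{-1/2}|y|\qquad(\phi\in\cU,\ y\in\cX_1).
\end{equation}

We shall pass from real to complex potentials in the following way. Let $g$ be holomorphic, possibly vector-valued, and bounded by $N^5$ on the disc $|z|\le N^{1/20}r$. Then
\begin{equation}\label{poly}
\sup_{|z|\le r}|g|\le C\sup_{[-r,r]}|g|+N^{-5}.
\end{equation}
Indeed, on the small disc $g$ is within $N^{-9}$ of its Taylor polynomial of degree $300$, and the two suprema are equivalent norms on such polynomials.

By \eqref{caseB} and \eqref{poly}, $|\chi_\phi\w'y|\le|y|$ for complex $\phi$ within $N^{-2/5}/2$ of a pseudo-orbit. For complex $\phi,\phi'$ within $N^{-9/20}$ of the same pseudo-orbit, Cauchy's estimate then gives
\begin{equation}\label{second}
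|(\chi_\phi-\chi_{\phi'})\w'(\hbar y_0+y_1)|\lesssim N^{2/5}|\phi-\phi'|\,(|y_0|+|y_1|)\qquad(y_0\in\cX,\ y_1\in\cX_1).
\end{equation}
For $y_0$ we only used that the second derivative of $m$ is $\lesssim\hbar^{-2}$.

\section{Proof of Theorem \ref{main}}\label{s:proof}

\subsection{The integral over potentials}

Let $\varepsilon=\hbar/N$. Consider functions $G$ on $\cX$ that are holomorphic and polynomially bounded in the strip. Define the oscillatory integral
\[
\F[G]=\text{const}\int_\cX\ee^{\ii\ip\phi{\w'^{-1}\phi}/2\varepsilon}\,G(\phi)\,\dd\phi,\qquad\F[1]=1.
\]
Let $a(\phi_+,\phi_-)$ be a holomorphic family of $k$-particle operators. Define $B(\phi_+,\phi_-)$ by \eqref{B}, with $u_+=u_{\phi_+}(t)$ and $u_-=u_{\bar\phi_-}(t)$. We assume that
\begin{equation}\label{size}
\|B\|_1\le\beta\,(1+|\phi_+|+|\phi_-|)^\mu
\end{equation}
in the strip. Let $I[a]$ be the result of applying $\F$ in $\phi_+$ and the complex conjugate integral in $\phi_-$ to \eqref{wick}.

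We now define the density $\mathfrak p$. For $n\in\cX$ put $\phi=\w'n$ and $d(n)=n-Pm(\phi)$. Define $\mathsf B_n:\cX\oplus\cX_1\to\cX$ and $\Theta_n$ by
\[
\mathsf B_n(g_0,g_1)=(1-P\chi_\phi\w')(\hbar g_0+g_1),\qquad\Theta_n=P\cC_\phi P+\mathsf B_n\mathsf B_n^*.
\]
If $\phi\in\cU$, then \eqref{caseB} shows that $\|\mathsf B_n\|\lesssim1$ and $|\mathsf B_n^*\eta|\ge|P_1\eta|-o(1)|\eta|$. With \eqref{caseA} we get
\begin{equation}\label{Theta}
(5L)^{-2}\le\Theta_n\lesssim1.
\end{equation}
Let $\cG=\{n\in\cX:|d(n)|\le L\sqrt{M/N}\}$. This set is compact. For $n\in\cG$ we have $|n|\lesssim1$, and $\w'n$ is a pseudo-orbit. Put
\[
\mathfrak p(n)=\Bigl(\frac N{2\pi}\Bigr)^{D/2}(\det\Theta_n)^{-1/2}\exp\Bigl(-\frac N2\ip{d(n)}{\Theta_n^{-1}d(n)}\Bigr).
\]

\begin{lemma}\label{l:main}
Under \eqref{size},
\[
I[a]=\int_\cG\mathfrak p(n)\Bigl(\tr\bigl(B(\w'n,\w'n)\Sigma_-^{(k)}\bigr)+O(\beta N^{-1/20})\Bigr)\dd n+O(\beta\ee^{-c'M}).
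\]
\end{lemma}

\begin{proof}
We may take $\beta=1$. Put $\sigma=\hbar N^{-1/2}$ and $\phi_\pm=\w'n\pm\sigma\eta/2$. Then
\[
I[a]=\Bigl(\frac{\sqrt N}{2\pi}\Bigr)^D\iint F(n,\eta)\,\dd n\,\dd\eta,\qquad F=\ee^{\ii\sqrt N\ip\eta n}\tr(B\mathcal D_k).
\]
Let $g_0,g_2\in\cX$ and $g_1\in\cX_1$ be independent standard Gaussian vectors. The integral is unchanged, and becomes absolutely convergent, if $F$ is replaced by
\[
\bar F(n,\eta)=\E\,F(n+\zeta,\eta+g_2),\qquad\zeta=N^{-1/2}(\hbar g_0+g_1).
\]
We call errors $O(\ee^{-c'M})$ \emph{negligible}. Factors $N^{CD}$ and $\ee^{T^C}$ do not affect this property. Since $D=o(M)$, the events $|g_i|>\sqrt M$ have negligible probability.

We use the following consequence of Cauchy's theorem. Suppose that $G$ is holomorphic and $|G(z)|\le\ee^{-M\im z/4}$ for $|\re z|\le\sqrt M$ and $0\le\im z\le1$. Then
\begin{equation}\label{shift}
\Bigl|\int_{-\sqrt M}^{\sqrt M}G(z)\,\ee^{-z^2/2}\dd z\Bigr|\le C\ee^{-M/4}.
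\end{equation}

\emph{Step 1: both potentials are pseudo-orbits.} In Steps 1 and 2 we average over $g_0$ and $g_2$ only. This is a standard Gaussian average in the variables $(n/\sigma,\eta)$. With $m_\pm=m(\phi_\pm)$, define
\[
d_1=n-\tfrac12P(m_++m_-),\qquad d_2=\sigma\eta-\w'P(m_+-m_-).
\]
In these variables, $\sqrt N(d_1,d_2)$ and $\cV$ have Lipschitz constants $\lesssim1$. In the strip, Dyson's expansion gives
\[
\tfrac12\tr\gamma(u_\phi^*u_\phi-1)=\tfrac N\hbar\ip{\im\phi}{m(\re\phi)}+O\bigl(NT\hbar^{-2}|\im\phi|^2\bigr).
\]
Let $(y_1,y_2)\in\cX^2$ be a unit vector and $0\le b\le1$. By Lemma \ref{l:det},
\[
|F(n+\ii b\sigma y_2,\eta+\ii by_1)|\le C\|B\|_1\exp\Bigl(-b\sqrt N\bigl(\ip{y_1}{d_1}+\ip{y_2}{d_2}\bigr)+T^C\Bigr).
\]
Put $M'=M+|n|+\sigma|\eta|$, and suppose that $\sqrt N|(d_1,d_2)|\ge M'$ at $(n,\eta)$. Choose $(y_1,y_2)$ parallel to $(d_1,d_2)$. Apply \eqref{shift}, with $M'$ in place of $M$, to the Gaussian coordinate in this direction. The average of $F$ is then $O(\ee^{-c'M'})$, and its integral over all such points is negligible. Since $|m_\pm|\lesssim1$, this covers every point with $|n|+\sigma|\eta|\ge L$.

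At the remaining points $|(d_1,d_2)|\le2\delta$. Then $|n|\lesssim1$. Moreover $\phi_\pm-\w'Pm_\pm=\w'd_1\pm d_2/2$, so $\phi_\pm$ are pseudo-orbits.

\emph{Step 2: the two potentials are close.} If $\cV\ge M$, the average is negligible by Lemma \ref{l:det}. Otherwise we bound $\Pi(\phi_+-\phi_-)$ by \eqref{det2}, and $(1-\Pi)(\phi_+-\phi_-)$ by Lemmas \ref{l:fine}(i) and \ref{l:weak}(ii). This gives $|\phi_+-\phi_-|\le L^2\delta$. After averaging over $g_1$ as well, we may therefore restrict $\bar F$ to the points where
\begin{equation}\label{region}
|n|\le L,\qquad \w'n\text{ is within }L^3\delta\text{ of a pseudo-orbit},\qquad|\eta|\le L^2MN^{1/3}.
\end{equation}
From now on all real potentials that occur lie in $\cU$. Throughout the strip $\|W-1\|\lesssim N^{-1/2}|\eta|=o(1)$. Hence $\|X^{-1}\|\le2$, and $\log\det X$ is holomorphic and bounded by $N$.

\emph{Step 3: the region $|\eta|\ge2M^4$ is negligible.} Fix $g_0$ and $g_2$ and absorb them in $(n,\eta)$, so that $|\eta|\ge M^4$. We have
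\[
\bigl|\cV-\ip\eta{\cC_{\w'n}\eta}^{1/2}\bigr|\lesssim N^{-1/2}|\eta|^2.
\]
If $|P_1\eta|\le|\eta|/2$, then \eqref{caseA} gives $\cV\ge M$ for all $|g_1|\le\sqrt M$, and we are done.

Otherwise let $y=P_1\eta/|P_1\eta|$ and $\psi=\w'y$. Write $g_1=M^{-3}zy+g_1'$, where $z$ is a standard Gaussian and $g_1'$ is an independent Gaussian vector. Fix $g_1'$ with $|g_1'|\le\sqrt M$. Varying $z$ translates both $\phi_\pm$ in the direction $\psi$. By Cauchy's estimate, $\|\partial_\psi W\|\lesssim\hbar^{-1}N^{-1/2}|\eta|$. By \eqref{region}, $\cV$ therefore varies by $\lesssim L^2M^{-3/2}N^{1/6}$ on the real segment $|z|\le2\sqrt M$. If $\cV\ge M$ on the whole segment, we are done again. We may thus assume that $\cV\le N^{1/6}/M$ on the whole segment.

Put $A_\pm=A_{\phi_\pm}(\psi)$, $Y=W-1$ and $\gamma_W=\gamma^{1/2}X^{-1}\gamma^{1/2}$. Then
\[
\partial_\psi W=\tfrac\ii\hbar(A_-W-WA_+),\qquad \gamma_W=\gamma-\gamma Y\gamma_W=\gamma-\gamma_WY\gamma.
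\]
Since $\partial_\psi\log\det X=\tr\gamma_W\partial_\psi W$, we obtain
\[
\tfrac\hbar\ii\,\partial_\psi\log\det X=N\ip\psi{m_--m_+}+\tr(\gb Y\gamma_WA_-)-\tr(\gamma_WY\gb A_+).
\]
In the last two terms, replace $\gamma_W$ by $\gamma$ and $A_-$ by $A_+$. The error is $\lesssim\cV|\eta|$, because $\|\gamma_W\|_2\le2\sqrt N$ and $\|Y\|+\|A_+-A_-\|\lesssim N^{-1/2}|\eta|$. These two terms then combine to $\tr Y[\gamma,A_+]$. Now use \eqref{caseB} along the segment from $\phi_-$ to $\phi_+$. We find
\[
|\partial_\psi\log\det X|\lesssim\bigl(S^{-1/2}+M^{-1}\bigr)\sqrt N|\eta|.
\]
By \eqref{poly}, $|\partial_z\log\det X|\le M^{-3}|\eta|/4$ on the complex disc $|z|\le2\sqrt M$. For $\im z\ge0$ the phase factor of $F$ has modulus at most $\ee^{-M^{-3}|\eta|\im z/2}$. Since $|\det X|\le1$ for real $z$, the average over $z$ is negligible by \eqref{shift}.

\emph{Step 4: the Gaussian integral.} Fix $n$ as in \eqref{region} and put $\phi=\w'n$. Let $\mathbf x=(g_0,g_1,\eta)$ range over the complex ball of radius $r=M^6$. Note that $r^3\le N^{1/50}$. Replacing $\eta$ by $-\eta$ inverts $W$, so $\log W$ is odd in $\eta$. At the point $(n+\zeta,\eta)$ we therefore have, with $\phi'=\phi+\w'\zeta$,
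\[
\log\det X=-\ii\sqrt N\ip\eta{m(\phi')}-\tfrac12\ip\eta{\cC_{\phi'}\eta}+O(T^Cr^3N^{-1/2}).
\]
Linearize $m$ at $\phi$ using \eqref{second}. Freeze $\cC$, $B$ and $X^{-1}$ at $\mathbf x=0$ using Cauchy's estimate. The result is
\[
F(n+\zeta,\eta)=\exp\Bigl(\ii\ip\eta{\sqrt Nd(n)+\mathsf B_n(g_0,g_1)}-\tfrac12\ip\eta{\cC_\phi\eta}\Bigr)\Phi(\mathbf x).
\]
Here $\Phi$ is holomorphic, $\Phi(0)=\tr(B(\phi,\phi)\Sigma_-^{(k)})$, and $|\Phi-\Phi(0)|\lesssim r^3N^{-1/10}$ on the ball.

Let $\Phi^\sharp$ be the Taylor polynomial of $\Phi$ of degree $\lfloor M\rfloor$. For $|\mathbf x|\le3M^4$ the difference $\Phi-\Phi^\sharp$ is negligible. For all complex $\mathbf x$,
\begin{equation}\label{sharp}
|\Phi^\sharp(\mathbf x)-\Phi(0)|\le N^{-1/20}\bigl(1+(2|\mathbf x|/r)^M\bigr).
\end{equation}
We replace $\Phi$ by $\Phi^\sharp$ and let the Gaussians range freely. Averaging over $(g_0,g_1)$ gives
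\[
\ee^{\ii\sqrt N\ip\eta{d(n)}-\ip\eta{\Theta_n\eta}/2}\;\E\,\Phi^\sharp\bigl((g_0,g_1)+\ii\mathsf B_n^*\eta,\eta\bigr).
\]
By \eqref{Theta} and \eqref{sharp}, we may extend the integration over $\eta$ to all of $\cX$. The average over $g_2$ then drops out. With the prefactor included, this integral is exactly
\[
\mathfrak p(n)\,\E\,\Phi^\sharp\bigl((g_0,g_1)+\ii\mathsf B_n^*\eta',\eta'\bigr),\qquad\eta'=\Theta_n^{-1/2}g_2+\ii\sqrt N\,\Theta_n^{-1}d(n).
\]
For $n\in\cG$, the argument of $\Phi^\sharp$ has $L^M$ norm at most $\Lambda\sqrt M\le r/2$. By \eqref{sharp}, the expectation is $\Phi(0)+O(N^{-1/20})$. For $n\notin\cG$, the exponential factor in $\mathfrak p$ is at most $\exp(-N|d(n)|^2/L)$. It dominates the growth in \eqref{sharp}, and the contribution is negligible.
\end{proof}

\subsection{Norm approximation of the many-body dynamics}

Add the terms $i=j$ to the interaction, so that it reads $\frac1{2N}\sum_{i,j}w(x_i-x_j)$, and call the resulting Hamiltonian $H$. The difference $H-H_N$ is a multiple of the particle number, and does not affect the evolution of $\rho$. Define the Hilbert-Schmidt operator
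\[
\Psi(t)=\F\bigl[\Gamma(u_\phi(t))\,\rho^{1/2}\bigr].
\]

\begin{lemma}\label{l:norm}
For $t\le T$ we have $\|\Psi(t)-\ee^{-\ii tH/\hbar}\rho^{1/2}\|_2\le\Lambda\tau$ and $\bigl|\int_\cG\mathfrak p-1\bigr|\le\Lambda\tau$.
\end{lemma}

\begin{proof}
Lemma \ref{l:main} with $k=0$ gives
\begin{equation}\label{mass}
\|\Psi(t)\|_2^2=\bigl(1+O(N^{-1/20})\bigr)\int_\cG\mathfrak p+O(\ee^{-c'M}).
\end{equation}
So the second claim follows from the first.

By \eqref{mom}, $\Psi$ lies in the domain of $H$ and is differentiable inside each cell. It is continuous at the ends of the cells, and $\Psi(0+)=\rho^{1/2}$. Indeed, in orthonormal coordinates the phase of $\F$ does not depend on the length of the last cell, and the integrand becomes independent of the coordinates of that cell as its length tends to zero. By Duhamel's formula it suffices to prove
\begin{equation}\label{resid}
\|\partial_t\Psi+\tfrac\ii\hbar H\Psi\|_2\le\Lambda\tau\,(1+\|\Psi\|_2).
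\end{equation}

Let $\theta\le\tau$ be the length of the last cell. For $0\le r\le1$ write $\phi(t-\theta r)=\sum_{i\le q}z_ir^i$ with $z_i\in\cK_L$. Then $\|z_i\|_\cK\le C\theta^{-1/2}|\phi|$. Let $J(r)$ be the vector with operator components
\[
J_a(r)=\A\bigl(u_\phi(t)\,\alpha_{t-\theta r}(e_a)\,u_\phi(t)^{-1}\bigr),\qquad a\le L.
\]
Let $[J]_i$ be the coefficient of $r^i$ in its $L^2([0,1])$ projection onto polynomials of degree at most $q$. For operator-valued functions of $\phi$, write $\langle\!\langle G\rangle\!\rangle=\F[G\,\Gamma(u_\phi(t))\rho^{1/2}]$, and $G\simeq G'$ if $\langle\!\langle G\rangle\!\rangle=\langle\!\langle G'\rangle\!\rangle$. Integration by parts gives
\begin{equation}\label{SD}
G\,\w'^{-1}z_i\simeq G\,[J]_i+\frac{\ii\varepsilon}\theta\sum_lc_{il}\,\partial_{z_l}G,
\end{equation}
where $(c_{il})$ is the inverse of the matrix $(1/(i+l+1))$.

Differentiate $\Psi$ in $t$, keeping $\phi$ fixed as a polynomial in $s$. Completing the square, we find
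\[
\ii\hbar\,\partial_t\Psi=H'\Psi-\tfrac N2\langle\!\langle\mathcal R\rangle\!\rangle,\qquad
\mathcal R=(z_0-\w'J(0))\cdot(\w'^{-1}z_0-J(0))-\F[z_0\cdot\w'^{-1}z_0],
\]
where $H'=\sum_ih_i+\frac N2J(0)\cdot\w'J(0)$. By \eqref{tail}, the pair potentials of $H$ and $H'$ differ by at most $CN^{-10}(\jb x\jb{x'})^{\mu/20}$. By Lemma \ref{l:main} and \eqref{mass}, the contribution of $H-H'$ to \eqref{resid} is at most $N^{-8}(1+\|\Psi\|_2)$. It remains to prove
\begin{equation}\label{Rbound}
\|\langle\!\langle\mathcal R\rangle\!\rangle\|_2\le\Lambda\varepsilon\tau\,(1+\|\Psi\|_2).
\end{equation}

Expand $J(r)$ in iterated commutators with $h+\phi$, up to order $4q$. A commutator with $h$ raises the order of a differential operator by at most one, and a commutator with $\phi$ lowers it. The components of $J(r)$ are therefore sums of terms
\begin{equation}\label{terms}
\text{const}\cdot\theta^l\,r^{l+i_1+\dots+i_d}\,z_{i_1}\cdots z_{i_d}\,\A(b),\qquad2d\le l<4q.
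\end{equation}
Here $z_i$ stands for one of its components, and $b$ is a differential operator independent of $\phi$. There is also a remainder $\A(b_\phi)$. By \eqref{mom}, in the scale of norms defined by $\Omega$, the operator $b_\phi$ has order at most $4q$ and norm $\lesssim\theta^{3q}(1+|\phi|)^C$.

A \emph{monomial} is $\varepsilon^{l'}\theta^lz_{i_1}\cdots z_{i_d}$ times a product of operators $\A(b)$. With $\lambda=\sqrt{\varepsilon/\theta}$, we assign to it
\[
\text{the size }\ \varepsilon^{l'}\theta^{l-d/2}\qquad\text{and the weight }\ \varepsilon^{l'}\theta^l(\theta^{i_1}+\lambda)\cdots(\theta^{i_d}+\lambda).
\]
The two agree if $d=0$. For a monomial $G$, normal ordering expresses $\|\langle\!\langle G\rangle\!\rangle\|_2^2$ as a sum of terms $I[a]$. Lemma \ref{l:main}, \eqref{mom} and \eqref{mass} give
\begin{equation}\label{sizebound}
\|\langle\!\langle G\rangle\!\rangle\|_2\lesssim(\text{size of }G)\,(1+\|\Psi\|_2).
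\end{equation}
This applies because all degrees and orders below are bounded by absolute constants, while $\mu$ is large. The same bound holds for products containing remainders, if each remainder is given the size $\theta^{3q}$.

Since $\theta^2\lambda\le1$, a term \eqref{terms} that contains $r^n$ has weight at most $C(\theta^n+\theta^2\lambda)$. Its size is at most one. It contributes to $[J]_i$ only if $n=i$ or $n>q$. It contributes to $\Delta:=[J]_0-J(0)$ only if $n>q$.

One application of \eqref{SD} cancels the constant in $\mathcal R$ and gives $\mathcal R\simeq(z_0-\w'J(0))\cdot\Delta$. From now on we replace $J$ by its expansion wherever it appears, and set aside the terms that contain a remainder. They will all have size at most $\tau^{2q}\le\varepsilon\tau$. A second application of \eqref{SD} leaves
\[
\Delta\cdot\w'\Delta+\sum_{a,a'}\w'_{aa'}[\Delta_a,J_{a'}(0)]+\ii\lambda^2\sum_lc_{0l}\,(\w'\partial_{z_l})\cdot\Delta.
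\]
The commutator of two operators $\A(b)$ is $\varepsilon$ times another such operator. The monomials in the three terms thus have weights at most $C(\theta^{q+1}+\theta^2\lambda)^2$, $C\varepsilon\theta$ and $C\lambda^2\theta^2$, respectively. Each of these is at most $C\varepsilon\tau$. All sizes are at most one.

Now use \eqref{SD} to remove one factor $z_i$ from each monomial that has one. The factor is either replaced by a term \eqref{terms} with $n\ge i$, or it is paired with a factor $z_l$ and the pair is replaced by $\lambda^2$. In both cases the weight grows by at most a constant, while the size is multiplied by at most $\tau^{1/2}$. After $4q$ rounds there are at most $\Lambda$ monomials. Those with $d=0$ have size at most $C\varepsilon\tau$, because their size equals their weight. The others have size at most $\tau^{2q}$. Thus \eqref{sizebound} proves \eqref{Rbound}.
\end{proof}

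\subsection{The law of the stochastic mean field}

Let $\tilde u_\phi$ solve $\ii\hbar\,\partial_s\tilde u=(h+\phi-\Ex(\tilde u\gamma\tilde u^{-1}))\tilde u$ with $\tilde u(0)=1$. We have
\begin{equation}\label{ex}
\Ex(\omega)=\frac1N\int\hat w(\mathbf k)\,\ee^{\ii\mathbf k\cdot x}\omega\,\ee^{-\ii\mathbf k\cdot x}\frac{\dd\mathbf k}{(2\pi)^3}.
\end{equation}
By Picard iteration, $\tilde u_\phi$ is holomorphic in the strip, and $\|\tilde u_\phi-u_\phi\|\lesssim N^{-2/3}$ there. Define $\tilde A_\phi$ and $\tilde m$ with $\tilde u_\phi$ in place of $u_\phi$, and put
\[
\ip\eta{\Xi(\phi)}=N^{-1/2}\tr\xi\tilde A_\phi(\eta),\qquad\hat m=\tilde m+N^{-1/2}\Xi.
\]
By uniqueness for \eqref{SHF}, the equation $n_*=\hat m(\w n_*)$ has exactly one solution $n_*\in\cY$, and $u=\tilde u_{\w n_*}$. Let $\zeta=N^{-1/2}(\hbar g_0+g_1)$ be as above and independent of $\xi$. Define
\[
\tilde n=Pn_*-\zeta\in\cX.
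\]

\begin{lemma}\label{l:law}
Let $\mathcal A$ be the event $|\w n_*-\w'\tilde n|\le N^{-9/20}$. If $\nu$ is large enough, depending on $N$ and $t$, then
\[
\mathbb P(\tilde n\in\dd n,\ \mathcal A)\ge(1-\Lambda\tau^{1/2})\,\mathfrak p(n)\,\dd n\qquad\text{on }\cG.
\]
\end{lemma}

\begin{proof}
Fix $n_0\in\cG$ and put $\phi_0=\w'n_0$. Let $\|\xi\|_*$ be the supremum of $|\Xi(\phi_0+\psi)|$ over complex $\psi$ with $|\psi|\le\hbar/T$. This is a seminorm in $G$, and $\|\xi\|_*\lesssim\|G\|_2$. We claim that, uniformly in $\nu$,
\begin{equation}\label{star}
\E\|\xi\|_*\lesssim1.
\end{equation}

To see this, iterate Duhamel's formula for $\tilde u_{\phi_0+\psi}^{\pm1}$ around $u_{\phi_0}^{\pm1}$, and use \eqref{ex}. In $\tilde A_{\phi_0+\psi}(\eta)$ there are at most $C^{d+d'}$ terms with $d$ factors $\psi$ and $d'$ exchange vertices. Each is an integral of products in which $\eta(s)$ and the $\psi(s_i)$ alternate with deterministic contractions. The trace of $\xi$ against such a product is a $(d+1)$-linear form on $\cK$. Since $\sum_ae_a(x)^2\le C$, the squared Hilbert-Schmidt norm of this form has expectation at most $C^{d+1}N$, by \eqref{cov}. By the Cauchy-Schwarz inequality in the times, each factor $\psi$ costs $C\sqrt T|\psi|/\hbar\le CT^{-1/2}$. Each exchange vertex costs $\lesssim N^{-2/3}$. Summing over $d$ and $d'$ proves \eqref{star}.

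Regard $\mathbf g=(g_0,g_1,\sqrt2G)$ as a standard real Gaussian vector, and define the linear map
\[
\mathsf J\mathbf g=\mathsf B_{n_0}(g_0,g_1)-P\Xi(\phi_0).
\]
By \eqref{cov} and the compactness of $\cG$, we have $\|\mathsf J\mathsf J^*-\Theta_{n_0}\|\le N^{-1/2}$ for large $\nu$, uniformly in $n_0$. Split $\mathbf g=\mathbf g_\parallel+\mathbf g_\perp$ along $\operatorname{Ran}\mathsf J^*$ and $\ker\mathsf J$. The two parts are independent. By Jensen's inequality, \eqref{star} also holds for the part $\xi_\perp$ of $\xi$ determined by $\mathbf g_\perp$. With probability at least $1-\tau$, we therefore have $\|\xi_\perp\|_*\le M$, and the first two components of $\mathbf g_\perp$ are bounded by $M$. Fix such a $\mathbf g_\perp$, and let $|\mathbf g_\parallel|\le M/L$. Then $\|\xi\|_*\le2M$ and $|\zeta|\le3\delta$.

For $|\phi-\phi_0|\le N^{-9/20}$, Cauchy's estimate shows that the derivative $\hat m'(\phi)$ differs from $\chi_\phi$ by at most $N^{-1/7}$ in norm. By Lemma \ref{l:fine}(ii), for every cell $I$,
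\begin{equation}\label{hatm}
\|Q\hat m'\|+\|\hat m'Q\|+\|\hat m'\w Q\|+\|1_I\hat m'1_I\|\lesssim\tau^2.
\end{equation}
Lemma \ref{l:fine}(i) gives $|Qm(\phi_0)|+|Q\w n_0|\lesssim\delta$. For $n$ close to $n_0$, the equation
\[
y=Q\hat m\bigl(\w(n+\zeta+y)\bigr)
\]
is therefore solved by contraction in the ball $|y|\le L\delta$ of $Q\cY$. Its solution is smooth, and $\|\partial_{\mathbf g}y\|\lesssim N^{-1/2}$. Put
\[
\mathsf E(n,\mathbf g)=\sqrt N\Bigl(n+\zeta-P\hat m\bigl(\w(n+\zeta+y)\bigr)\Bigr).
\]
If $\mathsf E(n,\mathbf g)=0$, then $n_*=n+\zeta+y$. In that case $\tilde n=n$ and $\mathcal A$ holds.

At $n=n_0$ the argument of $\hat m$ is
\[
\phi_0+\w'\zeta+Q\w(n_0+\zeta)+\w y+O(N^{-9}).
\]
The third and fourth terms have norm at most $\Lambda\delta$, and their derivatives in $\mathbf g$ are $\lesssim N^{-1/2}$. We remove them using \eqref{hatm}. We then linearize $m$ using \eqref{second}, and use Cauchy's estimate for $\tilde m-m$ and $\Xi-\Xi(\phi_0)$. This gives
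\[
\mathsf E(n_0,\mathbf g)=\sqrt Nd(n_0)+\mathsf J\mathbf g+\mathsf r(\mathbf g),\qquad|\mathsf r|\le\Lambda\tau^2M,\qquad\|\partial_{\mathbf g}\mathsf r\|\le\Lambda\tau^2.
\]
By \eqref{Theta} and contraction, $\mathsf E(n_0,\cdot)$ has a zero $\mathbf g_\parallel$ within $\Lambda\tau^2M$ of the point $-\mathsf J^*(\mathsf J\mathsf J^*)^{-1}\sqrt Nd(n_0)$. That point has norm at most $\Lambda\sqrt M$. Let $\varphi$ be the standard Gaussian density on $\operatorname{Ran}\mathsf J^*$. Since $D\le M\le\Lambda/\tau$, at this zero we have
\begin{equation}\label{ratio}
\frac{N^{D/2}\,\varphi(\mathbf g_\parallel)}{|\det\partial_{\mathbf g_\parallel}\mathsf E|}=\bigl(1+O(\Lambda\tau^{1/2})\bigr)\mathfrak p(n_0).
\end{equation}

The inverse of $\partial_n\mathsf E$ may be exponentially large, but causality controls its determinant. The density at time $s$ depends only on the potential at earlier times, and $P$ and $Q$ act cell by cell. Hence $N^{-1/2}\partial_n\mathsf E$ is block triangular with respect to the cells. By \eqref{hatm}, its diagonal blocks are $1+O(\Lambda\tau^2)$. Therefore
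\begin{equation}\label{causal}
|\det\partial_n\mathsf E|\ge(1-\Lambda\tau)N^{D/2}.
\end{equation}

The implicit function theorem gives a local diffeomorphism $n\mapsto\mathbf g_\parallel(n)$ along which $\mathsf E=0$. Its Jacobian is $|\det\partial_n\mathsf E|/|\det\partial_{\mathbf g_\parallel}\mathsf E|$. Combine \eqref{ratio} and \eqref{causal}, and integrate over $\mathbf g_\perp$ using Fatou's lemma. We find that the lower density of the measure $\mathbb P(\tilde n\in\cdot\,,\mathcal A)$ at $n_0$ is at least $(1-\Lambda\tau^{1/2})\mathfrak p(n_0)$. Lebesgue's differentiation theorem completes the proof.
\end{proof}

\subsection{Conclusion of the proof}

Let $a$ be a $k$-particle operator with $\|a\|\le1$. It satisfies \eqref{size} with $\beta=C^k$. Put
\[
\mathcal O(n)=N^{-k}\tr\Bigl(a\,\bigl(u_{\w'n}(t)\gamma\,u_{\w'n}(t)^*\bigr)^{\otimes k}\Sigma_-^{(k)}\Bigr).
\]
Each moment of the particle number divided by $N$ is bounded in $\rho$. By Lemmas \ref{l:main} and \ref{l:norm}, the same holds in $\Psi(t)$. These two lemmas therefore give
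\[
\tr\bigl(a\,\gamma_N^{(k)}(t)\bigr)=I[a]+O(\Lambda\tau)=\int_\cG\mathfrak p\,\mathcal O+O(\Lambda\tau).
\]

On the event $\mathcal A$ we have $\|u(t)-u_{\w'\tilde n}(t)\|\le N^{-1/10}$. Hence, on this event,
\[
N^{-k}\tr\bigl(a\,\omega(t)^{\otimes k}\Sigma_-^{(k)}\bigr)=\mathcal O(\tilde n)+O(N^{-1/10}).
\]
The left side is always bounded by $k!$. By Lemma \ref{l:norm}, the lower bound of Lemma \ref{l:law} accounts for all but $O(\Lambda\tau^{1/2})$ of the total probability. For large $\nu$ we conclude that
\[
N^{-k}\,\E\tr\bigl(a\,\omega(t)^{\otimes k}\Sigma_-^{(k)}\bigr)=\int_\cG\mathfrak p\,\mathcal O+O(\Lambda\tau^{1/2}).
\]
The errors are uniform in $a$ and in $t\le T$, and their sum is smaller than $N^{-c}$. Taking the supremum over $a$ proves Theorem \ref{main}. \qed

\end{document}
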